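\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\pk}{\mathfrak{a}}
\newcommand{\hh}{\widehat{h}}

\begin{document}

\title[Log-Correlated Last Passage Percolation]
{Last Passage Percolation on the Branching Random Walk and the Gaussian Free Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the heaviest directed path across an $n\times n$ box whose weights are given by a Gaussian branching random walk or by the discrete Gaussian free field. In both cases its weight has order $n(\log n)^{3/4}$, which answers a question of Ganguly, Ginsburg and Nam. For the free field we also prove a shape theorem, and we identify the limit shape by solving a Bellman equation in which scale takes the place of time.
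\end{abstract}
\maketitle

\section{Introduction}

Attach a weight $\omega(v)$ to each vertex of $\Z^2$. For $u\le v$ in the coordinatewise order, let $L(u,v)$ be the largest total weight of an up-right path from $u$ to $v$. We leave the last vertex out of the total, which makes no difference to any result below. For independent, identically distributed weights with light tails, it is classical that $L(0,v)$ grows linearly and has a deterministic limit shape; see Martin (2004).

Ganguly, Ginsburg and Nam (2024) asked what happens when all scales contribute equally to the weights. One of their two main examples is the \emph{branching random walk}. Here $n$ is a power of two, each dyadic square in $\{0,\ldots,n-1\}^2$ of side $1,2,4,\ldots,n$ carries an independent standard normal variable, and $\omega(v)$ is the sum of the variables of the squares that contain $v$. For the corner-to-corner passage time $L_n$ they showed that $\Var[L_n]$ has order $n^2$ and that
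\begin{equation}\label{eq:known}
c\,\frac{n(\log n)^{1/2}}{\log\log n}\le \E[L_n]\le Cn\log n .
\end{equation}
They left open the correct logarithmic factor, both for this model and for the Gaussian free field. As a step toward that question, Ganguly, Ginsburg and Jing (2026) studied directed paths in fractal percolation, a proxy for the high points of the field. For the parallel theory with independent weights, see Baslingker, Spivak and Vir\'ag (2026).

Here we answer the question by a multiscale analysis of paths. One step resembles an argument of Arlotto and Steele (2011), who bounded every policy for selecting a unimodal subsequence with a single bounded bookkeeping function. Its increments dominate the squares of the acceptance probabilities, so telescoping and the Cauchy--Schwarz inequality give a sharp bound. In our problem the analogs of their successive decisions are the refinements of a polygon from coarse scales to fine ones, and the state is the slope of an edge. A quadratic bookkeeping function gives the right power of $\log n$. The best bookkeeping function gives the constant as well.

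\subsection*{Main Results}

Neither side of \eqref{eq:known} is sharp.

\begin{Theorem}[Passage Time of the Branching Random Walk]\label{th:brw}
There are constants $0<c<C<\infty$ such that, for all large powers of two $n$,
$$
c\,n(\log n)^{3/4}\le \E[L_n]\le C\,n(\log n)^{3/4}.
$$
\end{Theorem}

Since $\Var[L_n]=O(n^2)$, bounds of the same form hold for $L_n$ with probability tending to one.

The \emph{Gaussian free field} on $\{0,\ldots,n\}^2$ is the centered Gaussian field whose covariance is the Green function of simple random walk killed on the boundary of the box. Its limit shape is described by one function and one constant.

The function is the solution of
\begin{equation}\label{eq:ode}
f(p)^3f''(p)=-\{p^2+(1-p)^2\}^{-2},\qquad f(0)=f(1)=0,
\end{equation}
that is continuous on $[0,1]$ and positive on $(0,1)$. Taliaferro (1979) proved that $f''+qf^{-\lambda}=0$ has exactly one such solution whenever $\lambda>0$ and $q$ is positive and continuous on $[0,1]$. Our $f$ is therefore symmetric about $1/2$, and it is smooth and strictly concave on $(0,1)$.

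For the constant, let $\Psi_b$ be the finite set of continuous functions on $[0,1]$ that vanish at both ends and have a constant integer slope in $[-b^3,b^3]$ on each interval $[i/b,(i+1)/b]$. Let $W(\psi)$ be the signed integral of planar white noise between the horizontal axis and the graph of $\psi$, so that $\Var[W(\psi)-W(\chi)]=\int|\psi-\chi|$. We set
$$
\EE(\psi)=\int_0^1\psi'(s)^2\,ds
\quad\text{and}\quad
M_b=\E\Big[\max_{\psi\in\Psi_b}\{W(\psi)-\EE(\psi)\}\Big].
$$

\begin{Theorem}[Limit Shape for the Free Field]\label{th:gff}
The limit $\alpha=\lim_{b\to\infty}M_b/\log b$ exists and lies in $(0,\infty)$. If we put $\Gamma(0,0)=0$ and
$$
\Gamma(x,y)=2^{11/4}(\alpha/3)^{3/4}\,(x+y)\,f\Big(\frac{x}{x+y}\Big),
$$
then the passage times of the free field on $\{0,\ldots,n\}^2$ satisfy
$$
\E\Big[\max_{u\le v}\big|L(u,v)-\Gamma(v-u)(\log n)^{3/4}\big|\Big]
=o\big(n(\log n)^{3/4}\big)\quad\text{as }n\to\infty.
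$$
\end{Theorem}

\begin{Corollary}[Straightness of Geodesics]\label{co:straight}
For the free field, the greatest distance from the diagonal to a heaviest path from $(0,0)$ to $(n,n)$ is $o(n)$ in probability.
\end{Corollary}

The exponent $3/4$ is familiar from the matching theorems of Shor (1986) and Leighton and Shor (1989), which concern the noise \emph{enclosed} by a curve; see also Talagrand (2014) and Ding and Wirth (2023). Lemmas \ref{lm:chain} and \ref{lm:tent} below adapt the chaining and triangle constructions of that literature. Ding and Goswami (2019) used a related multiscale improvement of paths in Liouville first passage percolation. The problem that defines $M_b$ is a lattice version of the one homogenized by Otto, Palmieri and Wagner (2026) and by Otto and Palmieri (2026). We share with them the device of treating many scales as one block, and the convergence of $M_b/\log b$ is an analog of their results. We do not use those results.

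\medskip
\noindent{\sl Organization of the Proofs.}
\smallskip

Section \ref{se:mean} develops the telescoping bound and proves Theorem \ref{th:brw}. The extra difficulty there comes from paths that run almost parallel to the sides of the dyadic squares. Section \ref{se:block} shows that, near a line segment, the free field acts like white noise whose strength depends on the slope. Section \ref{se:shape} uses this fact to find the best bookkeeping function and to prove Theorem \ref{th:gff}. Section \ref{se:conj} states two problems that remain open.

\section{Mean Bounds: Proof of Theorem \ref{th:brw}}\label{se:mean}

We describe a path by its first coordinate after $t$ steps. For a real function $h$ on $[0,N]$ and an interval $I\subset[0,N)$, put
\begin{equation}\label{eq:X}
X_I(h)=\sum_{t\in I\cap\Z}\omega\big(\lfloor h(t)\rfloor,\;t-\lfloor h(t)\rfloor\big),
\qquad X(h)=X_{[0,N)}(h).
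\end{equation}
If $h(0)=0$, $h(N)=x\in\Z$, and the slopes of $h$ lie in $[0,1]$, then $X(h)$ is the weight of a path from the origin to $(x,N-x)$. Every such path arises from exactly one $h$ whose slope on each unit interval is $0$ or $1$. For a function $\psi$ on $[0,1]$, we write $\psi^I$ for its copy on $I$ under the increasing affine change of variable.

If $Z$ is the maximum of finitely many jointly Gaussian variables, with any means and with variances at most $v$, then the Borell--Tsirelson inequality says that $\PP(|Z-\E Z|>u)\le2e^{-u^2/2v}$. Given at most $e^H$ such maxima $Z_k$, a union bound and an integration show that
\begin{equation}\label{eq:gauss}
\max_k|Z_k-\E Z_k|\le2(vH)^{1/2}+\zeta,
\quad\text{where }\zeta\ge0\text{ and }\E\zeta\le3v^{1/2}e^{-H}.
\end{equation}
No independence is needed.

\subsection*{Polygons and Their Bookkeeping}

Fix integers $N,b\ge2$ and a number $T\ge\max\{1,\log N\}$, and set
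$$
\delta=T^{-1/2},\qquad w_j=Nb^{-j},\qquad J^*=\lfloor\log_bN\rfloor .
$$
The \emph{blocks of level $j$} are the $b^j$ intervals $[iw_j,(i+1)w_j)$. Let $\HH$ be a finite family of functions on $[0,N]$ with slopes in $[0,1]$, with $h(0)=0$, and with a common value of $h(N)$.

For $h\in\HH$, let $h_j$ be the polygon that interpolates $h$ at the multiples of $w_j$. Let $\hh_j$ be the polygon obtained by rounding the interior vertices of $h_j$ down to multiples of $\delta w_j/b$. The slopes of $\hh_j$ lie in $[0,2]$, and $\hh_0=h_0$ does not depend on $h$. For a block $I$ of level $j$ we put
$$
\rho_I^2=\frac1{\delta^2w_j}\int_I(h_{j+1}'-h_j')^2 .
$$
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:sup}
|h_{j+1}-h_j|\le\delta w_j\rho_I
\quad\text{and}\quad
|\hh_{j+1}-\hh_j|\le\delta w_j(1+\rho_I)\quad\text{on }I.
\end{equation}
Finally, let $\rho_j^2$ be the average of $\rho_I^2$ over the blocks of level $j$, and set
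$$
R_j=R_j(h)=\Big\lceil1+\max_{i\le j}b^{-(j-i)/2}\rho_i\Big\rceil .
$$

\begin{Lemma}[Telescoping over Scales]\label{lm:tel}
Every $h\in\HH$ satisfies
\begin{equation}\label{eq:tel}
\sum_{j<J^*}R_j^2\le16\,T .
\end{equation}
Moreover, for $k=j$ and for $k=j+1$, the functions with $R_j(h)=R$ produce at most $\exp\{Cb^k\log(bR)\}$ sequences $(\hh_0,\ldots,\hh_k)$, where $C$ is an absolute constant.
\end{Lemma}

\begin{proof}
The bookkeeping function is $N^{-1}\int(h_j')^2$, which lies in $[0,1]$. Since $h_j'$ is the block average of $h_{j+1}'$, this quantity increases by exactly $\delta^2\rho_j^2$ from level $j$ to level $j+1$. Hence $\sum\rho_j^2\le T$. Now \eqref{eq:tel} follows from $R_j^2\le8+2\sum_{i\le j}b^{-(j-i)}\rho_i^2$ and $J^*\le T/\log2$.

By \eqref{eq:sup}, once $\hh_i$ is known, $\hh_{i+1}$ is specified by $b^{i+1}$ integers whose average absolute value is at most $b^2(2+\rho_i)$. If $R_j=R$ and $i\le j$, then $\rho_i\le b^{(j-i)/2}R$. At most $\{2e(A+1)\}^d$ vectors in $\Z^d$ have average absolute value at most $A$, so the logarithm of the number of choices for $\hh_{i+1}$ is at most $Cb^{i+1}(j-i+1)\log(bR)$. It remains to sum over $i<k$.
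\end{proof}

In the next lemma, $X$ need not have the form \eqref{eq:X}.

\begin{Lemma}[Chaining Bound]\label{lm:chain}
Let $X$ be a centered Gaussian process such that, for all $h\in\HH$ and $j<J^*$,
$$
\Var[X(\hh_{j+1})-X(\hh_j)]\le vN(1+\delta w_jR_j),
\qquad
\Var[X(h)-X(\hh_{J^*})]\le vN .
$$
Then, for $0\le J\le J^*$,
$$
\E\Big[\max_{h\in\HH}\{X(h)-X(\hh_J)\}\Big]
\le C_b\,v^{1/2}\Big\{NT^{1/4}(J^*-J+1)^{1/2}+(N\log|\HH|)^{1/2}\Big\}.
$$
\end{Lemma}

\begin{proof}
For each $j$ and $R$, apply \eqref{eq:gauss} with $H=C_bb^jR$ to the increments that come from functions with $R_j=R$. Adding the remainders over $R$, we find that for all $h$ at once
$$
X(\hh_{j+1})-X(\hh_j)\le C_b\,v^{1/2}N\big\{\delta^{1/2}R_j+(R_j/w_j)^{1/2}\big\}+\zeta_j,
$$
where $\E\zeta_j\le C_bv^{1/2}N(\delta^{1/2}+w_j^{-1/2})$. By \eqref{eq:tel} and the Cauchy--Schwarz inequality,
$$
\delta^{1/2}\sum_{J\le j<J^*}R_j\le4T^{1/4}(J^*-J)^{1/2}.
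$$
Also $R_j\le4T^{1/2}$, so $\sum_j(R_j/w_j)^{1/2}\le CT^{1/4}$. The last increment $X(h)-X(\hh_{J^*})$ has expected maximum at most $(2vN\log|\HH|)^{1/2}$.
\end{proof}

\subsection*{Proof of the Upper Bound (Stopping at Steep Slopes)}

Split the weight of a path according to whether it leaves a vertex upward or to the right. By symmetry it suffices to bound the first part. A path corresponds to integers $0=y_0\le y_1\le\cdots\le y_n=n-1$, where the path climbs from $y_x$ to $y_{x+1}$ in column $x$. The first part is then $V_{[0,n)}(y)$, where
$$
V_Q(y)=\sum_{x\in Q\cap\Z}\int_{y_x}^{y_{x+1}}\omega(x,\lfloor z\rfloor)\,dz .
$$
This formula also makes sense for real nondecreasing sequences, which we regard as polygons.

Let $\QQ_0=\{[0,n)\}$. For $k\ge1$, let $\QQ_k$ be the Calder\'on--Zygmund family of maximal dyadic intervals, of length at least one, on which the average slope of $y$ exceeds $2^k$. Each member of $\QQ_{k+1}$ lies in a member of $\QQ_k$, and
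\begin{equation}\label{eq:cz}
\sum_{Q\in\QQ_k}|Q|\le2^{-k}n .
\end{equation}
Let $y^{(k)}$ be obtained by replacing $y$ with its chord on each member of $\QQ_k$. By maximality, the slopes of $y^{(k)}$ are at most $2^{k+1}$. Also $y^{(0)}$ is a fixed line, and $y^{(k)}=y$ for $k=\log_2n$. Therefore
\begin{equation}\label{eq:czsum}
V_{[0,n)}(y)=V_{[0,n)}(y^{(0)})+\sum_{k<\log_2n}\ \sum_{Q\in\QQ_k}\big\{V_Q(y^{(k+1)})-V_Q(y^{(k)})\big\}.
\end{equation}

Intervals of length one contribute nothing. Fix $k$, an interval $Q$ of length $N\ge2$, and the two values of $y$ at the ends of $Q$. Put $a=2^{k+2}$, identify $Q$ with $[0,N)$, and write $y^{(k+1)}=y_-+ah$ on $Q$, where $y_-$ is the left endpoint value. As $y$ varies subject to $Q\in\QQ_k$, the functions $h$ form a family $\HH$ of the kind considered above. Each is determined by the integer values of $y$ on $Q$, so
$$
\log|\HH|\le\log\binom{aN+N}{N}\le CN\log n .
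$$
We will apply Lemma \ref{lm:chain} to $\widetilde X(h)=V_Q(y_-+ah)$, with $b=2$ and $T=\log n$.

Suppose that $g$ and $h$ have slopes in $[0,2]$ and take the prescribed values at $0$ and $N$. Suppose also that $|g-h|\le D_I$ on each block $I$ of length $w=w_j$, and that $|g-h|\le\eta\le w$ at the multiples of $w$. We claim that
\begin{equation}\label{eq:brwvar}
\Var[\widetilde X(g)-\widetilde X(h)]\le Ca^{3/2}\Big(\sum_IwD_I+N\eta\Big).
\end{equation}
Squares of side $s\ge N$ have the same coefficients in the two sums. For $s<N$, consider a dyadic column of width $s$. The coefficient of a square of side $s$ in this column is the length of its overlap with the interval of heights climbed in the column. If the intervals for $g$ and $h$ have a symmetric difference of length $\lambda$, these squares add at most $\lambda\min\{\lambda,s\}\le\lambda^{3/2}s^{1/2}$ to the variance.

If $s\le w$ and the column lies over $I$, then $\lambda\le4a\min\{D_I,s\}$. There are $w/s$ such columns, so the sum over dyadic $s\le w$ is at most
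$$
Ca^{3/2}w\sum_s\min\{s,\;D_I^{3/2}s^{-1/2}\}\le Ca^{3/2}wD_I .
$$
If $s>w$, then $\lambda\le2a\eta$, and these scales add at most $CN(a\eta)^{3/2}w^{-1/2}\le Ca^{3/2}N\eta$. This proves \eqref{eq:brwvar}.

By \eqref{eq:sup} and \eqref{eq:brwvar}, Lemma \ref{lm:chain} applies with $v=Ca^{3/2}$. Thus
$$
Z=a^{-3/4}N^{-1}\max_{h\in\HH}\{\widetilde X(h)-\widetilde X(h_0)\}
$$
has mean at most $CT^{3/4}$. The case $w=N$ of \eqref{eq:brwvar} shows that $Z$ is a maximum of Gaussian variables with bounded variances. There are at most $2n^4$ choices of $k$, $Q$ and the endpoint values. If $Z^*$ is the largest of the corresponding positive parts $Z^+$, then \eqref{eq:gauss} gives $\E Z^*\le CT^{3/4}$. From \eqref{eq:cz} and \eqref{eq:czsum} we conclude that
$$
\E\Big[\max_yV_{[0,n)}(y)\Big]\le\sum_{k\ge0}2^{-k}n\,2^{3(k+2)/4}\,\E Z^*\le Cn(\log n)^{3/4}.
$$

\subsection*{Proof of the Lower Bound (A Coarse-to-Fine Policy)}

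We return to the process \eqref{eq:X}. Our policy offers each edge of the current polygon one small tent, and accepts the tent if it adds weight. Put $\psi_0(s)=\min\{s,1-s\}$. For even $N$, call $h$ \emph{central} if $h(0)=0$, $h(N)=N/2$, and its slopes lie in $[1/4,3/4]$.

\begin{Lemma}[Value of the Tent Policy]\label{lm:tent}
Suppose that the weights are centered Gaussian and satisfy the following conditions, with constants $c_0>0$ and $C_0\ge12$.
\begin{enumerate}
\item[(a)] If $g,h$ are central, $r\ge1$ and $|g-h|\le r$, then $\Var[X(g)-X(h)]\le C_0Nr$.
\item[(b)] If a central $h$ has a constant slope in $[1/3,2/3]$ on an interval $I$ of length $w$, and $C_0\le r\le w/C_0$, then $\Var[X_I(h+r\psi_0^I)-X_I(h)]\ge c_0wr$.
\end{enumerate}
Then $\E[L(0,(N/2,N/2))]\ge cN(\log N)^{3/4}$ for large even $N$, where $c>0$ depends only on $c_0$ and $C_0$.
\end{Lemma}

\begin{proof}
Take $T=\log N$, let $b$ be a large even constant, and let $J$ be the last level with $w_J\ge T$. Start from $h_0(t)=t/2$. Given $h_j$, call a block of level $j$ \emph{active} if the slope of $h_j$ there lies in $[1/3,2/3]$. To form $h_{j+1}$, add $\delta w_j\psi_0^I$ on each active block $I$ where this increases $X_I$.

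For large $N$ all these polygons are central. Whichever tents are accepted, orthogonality of the slope increments gives
$$
N^{-1}\int(h_j'-1/2)^2\le j\delta^2\le1/\log b ,
$$
so at least half of the blocks are active when $b$ is large.

For each \emph{deterministic} candidate $h$ for $h_j$, let
$$
Z(h)=\sum_{I\text{ active}}\big\{X_I(h+\delta w_j\psi_0^I)-X_I(h)\big\}^+ .
$$
Condition (b) gives $\E Z(h)\ge c_1N\delta^{1/2}$, where $c_1$ does not depend on $b$. By (a), $Z(h)$ is a maximum, over sets of active blocks, of Gaussian variables with variances at most $C_0N\delta w_j$. There are at most $\exp(2b^{j-1})$ candidates, so \eqref{eq:gauss} gives
$$
\E[X(h_{j+1})-X(h_j)]\ge N\delta^{1/2}\big\{c_1-(8C_0/b)^{1/2}-3C_0^{1/2}b^{-j/2}\big\}.
$$
Fix $b$ so that the middle term is at most $c_1/2$, and sum over $j<J$. Since $\E X(h_0)=0$ and $J\sim T/\log b$, the lemma follows.
\end{proof}

It remains to check (a) and (b) for the branching random walk, with $N=2(n-1)$. In each case the variance equals $\sum_B(n_B-n_B')^2$, where $n_B$ and $n_B'$ count the vertices of the two paths in the dyadic square $B$.

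For (a), a path has at most $2s$ vertices in a square of side $s$, so the squares of side $s$ contribute at most $4Ns$. Also, the two paths cross any horizontal or vertical line at times that differ by $O(r)$. Hence $|n_B-n_B'|\le Cr$, and only $O(N/s)$ squares of side $s$ are met. The variance is therefore at most $CN\sum_s\min\{s,r^2/s\}\le CNr$.

For (b), take the dyadic side $s\in(r/64,r/32]$. Suppose that a square $B$ of this side contains the vertex of $h$ at a time $t$ in the middle half of $I$. Every vertex of $B$ has a time within $2s$ of $t$ and a first coordinate below $h(t)+s$. At such times $h+r\psi_0^I$ is at least $h(t)+r/4-2s\ge h(t)+6s$, so the second path misses $B$. There are $O(w/s)$ such squares, and together they hold at least $w/2-1$ vertices of the first path. By the Cauchy--Schwarz inequality they contribute at least $cws$. This completes the proof of Theorem \ref{th:brw}.

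\section{Intermezzo: The Free Field Near a Line Segment}\label{se:block}

Until the end of Section \ref{se:shape}, the weights are those of the free field $\varphi$ on all of $\Z^2$, pinned at the origin. Its covariance is $\pk(u)+\pk(v)-\pk(u-v)$, where the potential kernel $\pk$ satisfies $\pk(0)=0$ and
\begin{equation}\label{eq:kernel}
\pk(z)=(2/\pi)\log|z|+\kappa+O(|z|^{-2})
\end{equation}
for a constant $\kappa$ (Lawler and Limic 2010, Section 4.4).

For any real functions $g$ and $h$ we have
\begin{equation}\label{eq:area}
\Var[X(g)-X(h)]\le8\sum_{t=0}^{N-1}\big(1+|g(t)-h(t)|\big).
\end{equation}
Indeed, by Thomson's principle the variance is at most four times the energy of any flow with unit sources at the vertices of $g$ and unit sinks at those of $h$. For each $t$, send one unit between the two vertices of time $t$ along the zigzag that uses the antidiagonals $t$ and $t+1$. These zigzags are edge disjoint, and each has $2|\lfloor g(t)\rfloor-\lfloor h(t)\rfloor|$ edges.

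Near a line, \eqref{eq:area} has an asymptotically exact form. Set
$$
\sigma(p)^2=4/\{p^2+(1-p)^2\}.
$$

\begin{Lemma}[White Noise Limit]\label{lm:local}
Fix Lipschitz functions $\psi$ and $\chi$ on $[0,1]$. Let $I$ have length $w$, and let $\ell$ be affine with slope $p\in[0,2]$. If $r\to\infty$ and $r/w\to0$, then, uniformly in $I$ and $\ell$,
$$
\frac1{wr}\Var\big[X_I(\ell+r\psi^I)-X_I(\ell+r\chi^I)\big]=\sigma(p)^2\int_0^1|\psi-\chi|+o(1).
$$
\end{Lemma}

\begin{proof}
It suffices to consider sequences along which $p$ converges. If $u_t$ and $v_t$ are the vertices in the two sums, the variance is $\sum_{t,t'}K(t,t')$, where
$$
K(t,t')=\pk(u_t-v_{t'})+\pk(v_t-u_{t'})-\pk(u_t-u_{t'})-\pk(v_t-v_{t'}).
$$
The terms with $t=t'$ contribute $O(w\log r)=o(wr)$. For the others, write $t'=t+r\tau$. We have $|u_t-v_t|\le Cr$, and the four arguments of $\pk$ have lengths between $r|\tau|/2$ and $Cr(1+|\tau|)$. Thus \eqref{eq:kernel} gives $|K|\le C\log(1+\tau^{-2})$; for large $|\tau|$ this is the usual bound on a mixed second difference of $\log|z|$.

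Let $s\in[0,1]$ be the relative position of $t$ in $I$, and put $\mathbf e=(p,1-p)$ and $\mathbf d=\{\psi(s)-\chi(s)\}(1,-1)$. For almost every $(s,\tau)$, the term $K$ converges to
$$
(2/\pi)\big\{\log|\tau\mathbf e+\mathbf d|+\log|\tau\mathbf e-\mathbf d|-2\log|\tau\mathbf e|\big\}.
$$
For complex $z$ one has $\int_{-\infty}^\infty\log|1-z^2/\tau^2|\,d\tau=2\pi|\mathrm{Im}\,z|$. The limit therefore has $\tau$-integral $4|\det(\mathbf e,\mathbf d)|/|\mathbf e|^2=\sigma(p)^2|\psi(s)-\chi(s)|$, and dominated convergence finishes the proof.
\end{proof}

Take $\HH$ to be the set of lattice paths with given endpoints, so that $|\HH|\le2^N$. By \eqref{eq:sup} and \eqref{eq:area}, Lemma \ref{lm:chain} applies with $v=C_b$. By \eqref{eq:area} and Lemma \ref{lm:local}, Lemma \ref{lm:tent} applies too. For large even $N$ we thus have
\begin{equation}\label{eq:order}
cN(\log N)^{3/4}\le\E[L(0,(N/2,N/2))]\le CN(\log N)^{3/4}.
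\end{equation}

We also need to know that functions of large energy contribute little to $M_b$. Let $\Psi_b^\circ$ be the set of $\psi\in\Psi_b$ with $\EE(\psi)\le(\log b)^{3/2}$, and define $M_b^\circ$ like $M_b$ but with $\Psi_b^\circ$ in place of $\Psi_b$.

\begin{Lemma}[Truncation]\label{lm:trunc}
One has $M_b-M_b^\circ\to0$ as $b\to\infty$.
\end{Lemma}

\begin{proof}
Let $1\le R\le2b^3$. The members of $\Psi_b$ with $\EE(\psi)\le R^2$ have total variation at most $R$. By the standard entropy bound for functions of bounded variation, they can be covered by $e^{CR/u}$ balls of radius $u$ in $L^1$. Distinct members are at least $cb^{-2}$ apart in $L^1$. Dudley's entropy integral then bounds the expected maximum of $W$ over this set by
$$
C\int_{c/b}^{2\sqrt R}\frac{R^{1/2}}{u}\,du\le CR^{1/2}\log b .
$$
Take $R=2^k(\log b)^{3/4}$ with $k\ge1$. The last bound is at most $CR^{11/6}$, which is below $R^2/8$ for large $b$. The variances are at most $R$, so Gaussian concentration gives
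$$
\E\Big[\max_{R^2/4<\EE(\psi)\le R^2}\{W(\psi)-\EE(\psi)\}^+\Big]\le CR^{1/2}e^{-R^3/128}.
$$
Since $0\in\Psi_b^\circ$, the sum of these bounds over $k$ dominates $M_b-M_b^\circ$, and it tends to zero.
\end{proof}

\section{Limit Shape: Proof of Theorem \ref{th:gff}}\label{se:shape}

Put $A(\beta)=2^{11/4}(\beta/3)^{3/4}$ and $T=\log N$. Fix $p\in(0,1)$, take integers $x_N$ with $x_N/N\to p$, and write
$$
m_N=\frac{\E[L(0,(x_N,N-x_N))]}{NT^{3/4}} .
$$

\begin{Proposition}\label{pr:main}
Let $\beta>0$.
\begin{enumerate}
\item[(i)] If $\beta>\liminf_bM_b/\log b$, then $\limsup_Nm_N\le A(\beta)f(p)$.
\item[(ii)] If $\beta<\limsup_bM_b/\log b$, then $\liminf_Nm_N\ge A(\beta)f(p)$.
\end{enumerate}
\end{Proposition}

In both parts we fix $\beta$ and a small $\varepsilon>0$, then choose $b$, and then let $N\to\infty$. Constants $c$ and $C$ may depend on $\beta$ and $\varepsilon$, but \emph{not on $b$}.

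\subsection*{A Bellman Equation}

Think of $U(t,p)$ as the weight per step that can still be gained on an edge of slope $p$ and length $e^t$. For a smooth $U$ with $U_{pp}<0$, define
\begin{equation}\label{eq:param}
\mu=-U_{pp}/2,\qquad\theta=(\sigma/\mu)^{2/3},\qquad
\gamma=\sigma\theta^{1/2}=\mu\theta^2=\sigma^{4/3}\mu^{-1/3}.
\end{equation}
Thus $\theta$ is the change of slope at which the gain from the noise and the loss from concavity have the same size $\gamma$.

Let $\ell$ have slope $p$ on an interval $I$ of length $w$. If $b$ is fixed, $\theta\to0$ and $\theta w\to\infty$, then Lemma \ref{lm:local} and the finiteness of $\Psi_b$ give
\begin{equation}\label{eq:cell}
\E\Big[\max_{\psi\in\Psi_b}\big\{X_I(\ell+\theta w\psi^I)-X_I(\ell)-\gamma w\EE(\psi)\big\}\Big]=\gamma w\{M_b+o(1)\},
\end{equation}
uniformly in $I$ and $\ell$. The same holds for $\Psi_b^\circ$ and $M_b^\circ$.

One refinement lowers $t$ by $\log b$, which suggests the equation $U_t=\beta\gamma$. For $U=At^{3/4}f(p)$, equation \eqref{eq:ode} gives $\gamma=(32/A)^{1/3}t^{-1/4}f(p)$. Consequently
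\begin{equation}\label{eq:bellman}
U(t,p)=A(\beta)\,t^{3/4}f(p)\quad\text{satisfies}\quad U_t=\beta\gamma .
\end{equation}
Our new bookkeeping function will be
$$
\Phi_j=\int_0^NU\big(t_j,h_j'(s)\big)\,ds,\qquad\text{where }t_j=t_0-j\log b .
$$

\subsection*{Proof of the Upper Bound (Bookkeeping for an Arbitrary Path)}

To stay away from the singularities of \eqref{eq:bellman}, we take $t_0=(1+\varepsilon)T$ and
$$
U(t,p)=A(\beta)\,t^{3/4}F(p),\qquad F(p)=f\Big(\frac12+\frac{p-1/2}{1+\varepsilon}\Big).
$$
On a neighborhood of $[0,1]$ the function $F$ is smooth, with $F>0$ and $F''<0$. Since $\sigma$ decreases away from $1/2$, the calculation behind \eqref{eq:bellman} now gives
\begin{equation}\label{eq:super}
\beta\gamma\le(1+\varepsilon)U_t .
\end{equation}
Choose $b$ with $M_b<\beta\log b$, and let $J$ be the last level with $w_J\ge T$. For $j\le J$ we have $\varepsilon T\le t_j\le2T$, so $c\delta\le\theta\le C\delta$ and $\gamma\le C\delta^{1/2}$.

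Consider a lattice path $h$ and a level $j<J$, and write $w=w_j$. On a block $I$ of this level, let $p_I$ be the slope of $h_j$. Let $\mu_I,\theta_I,\gamma_I$ be the values \eqref{eq:param} at time $t_{j+1}$ and at the slope of $\hh_j$, which is $p_I+O(\delta)$.

Call $I$ \emph{tame} if $|h_{j+1}'-h_j'|\le(b^3-1)\theta_I$ on $I$. On a tame block, rescale $(h_{j+1}-h_j)/(\theta_Iw)$ to $[0,1]$ and round its vertices down to multiples of $1/b$. This changes each slope by less than one and yields some $\psi_I\in\Psi_b$. On any other block we have $\rho_I^2\ge cb^5$, and there we put $\psi_I=0$.

Let $g$ equal $\hh_j+\theta_Iw(\psi_I)^I$ on each block $I$. For both kinds of block, \eqref{eq:sup} gives
\begin{equation}\label{eq:g}
|g-\hh_j|\le C\delta w(1+\rho_I),\qquad
|\hh_{j+1}-g|\le C\delta w\big(b^{-1}+b^{-2}\rho_I^2\big)\quad\text{on }I .
\end{equation}
We bound the two increments, from $\hh_j$ to $g$ and from $g$ to $\hh_{j+1}$, uniformly over the paths with $R_j=R$. For large $N$ we have $\delta w/b\ge1$, so the term $1$ in \eqref{eq:area} can be absorbed.

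For the first increment, fix $\hh_j$, and let $Z$ be the maximum of
$$
X(g)-X(\hh_j)-\sum_I\gamma_Iw\EE(\psi_I)
$$
over the paths with this $\hh_j$ and with $R_j=R$. Maximizing separately in each block and using \eqref{eq:cell}, we get $\E Z\le\sum_I\gamma_Iw\beta\log b$ for large $N$. By \eqref{eq:area} and \eqref{eq:g}, the variances in this maximum are at most $CN\delta wR$. Lemma \ref{lm:tel} leaves at most $\exp\{Cb^j\log(bR)\}$ choices of $\hh_j$. The main term of \eqref{eq:gauss} is then at most
$$
CN\delta^{1/2}\{R\log(bR)\}^{1/2}.
$$

The second increment $X(\hh_{j+1})-X(g)$ is centered, with variance at most $CN\delta w(b^{-1}+b^{-2}R^2)$. Since $|\Psi_b|\le(2b^3+1)^b$, there are at most $\exp\{Cb^{j+1}\log(bR)\}$ pairs $(g,\hh_{j+1})$. Here the main term of \eqref{eq:gauss} is at most
$$
CN\delta^{1/2}\{(1+R^2/b)\log(bR)\}^{1/2}.
$$

In both cases we may take $H\ge4\log(2R)$, so the remainders in \eqref{eq:gauss} are summable over $R$. We conclude that, for all paths at once,
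\begin{equation}\label{eq:step}
\begin{split}
X(\hh_{j+1})-X(\hh_j)\le{}&\sum_I\gamma_Iw\{\beta\log b+\EE(\psi_I)\}\\
&+CN\delta^{1/2}\big\{(R_j\log b)^{1/2}+R_j^{3/2}\big\}+\zeta_j,
\end{split}
\end{equation}
where $\E\zeta_j\le CN\delta^{1/2}$.

Next we charge the first sum to $\Phi$. By \eqref{eq:super}, for large $N$,
$$
\gamma_I\beta\log b\le(1+\varepsilon)^2\{U(t_j,p_I)-U(t_{j+1},p_I)\}.
$$
On a tame block, the function $h_{j+1}'-p_I$ has mean zero and is uniformly $o(1)$. The rounding rule, the identity $\gamma_I=\mu_I\theta_I^2$ and Taylor's formula therefore give
\begin{align*}
\gamma_Iw\EE(\psi_I)
&\le(1+\varepsilon)\mu_I\int_I(h_{j+1}'-p_I)^2+(1+\varepsilon^{-1})\gamma_Iw\\
&\le(1+\varepsilon)^2\int_I\{U(t_{j+1},p_I)-U(t_{j+1},h_{j+1}')\}+Cw\delta^{1/2}.
\end{align*}
The final bound holds on the other blocks too, because there $\psi_I=0$ and the last integral is nonnegative by concavity. So the first sum in \eqref{eq:step} is at most $(1+\varepsilon)^2(\Phi_j-\Phi_{j+1})+CN\delta^{1/2}$, and the differences telescope.

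The error terms are controlled by the quadratic bookkeeping function. Since $J\le T/\log b$, H\"older's inequality and \eqref{eq:tel} give
$$
\sum_{j<J}\big\{(R_j\log b)^{1/2}+R_j^{3/2}\big\}\le CT(\log b)^{-1/4}.
$$
Finally, $J^*-J=O(\log T)$, so by Lemma \ref{lm:chain} the levels beyond $J$ contribute $o(NT^{3/4})$. Since $\E X(\hh_0)=0$ and $\Phi_J\ge0$, we obtain
$$
\limsup_Nm_N\le(1+\varepsilon)^{11/4}A(\beta)F(p)+C(\log b)^{-1/4}.
$$
Let $b\to\infty$ through values with $M_b<\beta\log b$, and then let $\varepsilon\to0$. This proves (i).

\subsection*{Proof of the Lower Bound (Following the Bellman Policy)}

Now let $U$ be exactly the function in \eqref{eq:bellman}. Take $t_0=T$ and $J=\lfloor(1-\varepsilon)T/\log b\rfloor$. By Lemma \ref{lm:trunc}, there are arbitrarily large $b$ with $M_b^\circ>\beta\log b$, and we fix one of them.

Start from the line $h_0(s)=sx_N/N$. Given $h_j$, call a block $I$ of level $j$ \emph{active} if its slope $p_I$ lies in $[\varepsilon,1-\varepsilon]$. On such a block, evaluate \eqref{eq:param} at $(t_{j+1},p_I)$; again $c\delta\le\theta_I\le C\delta$. With $w=w_j$, choose $\psi_I\in\Psi_b^\circ$ to maximize
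$$
X_I(h_j+\theta_Iw\psi^I)-X_I(h_j)-\gamma_Iw\EE(\psi).
$$
To form $h_{j+1}$, add $\theta_Iw(\psi_I)^I$ on each active block and leave the other blocks unchanged. A slope changes by at most $Cb^3\delta=o(1)$, so all slopes remain in $[0,1]$.

For a deterministic candidate $h$ for $h_j$, let $Z(h)$ be the sum of these block maxima. By \eqref{eq:cell}, for large $N$ its mean is at least $\sum_{I\text{ active}}\gamma_Iw\beta\log b$. Members of $\Psi_b^\circ$ are bounded by $(\log b)^{3/4}$, so $Z(h)$ is a maximum of Gaussian variables with variances at most $CN\delta w(\log b)^{3/4}$. The number of candidates is at most $\prod_{i<j}|\Psi_b|^{b^i}\le\exp(Cb^j\log b)$. Hence \eqref{eq:gauss} gives
$$
X(h_{j+1})-X(h_j)\ge\sum_{I\text{ active}}\gamma_Iw\{\beta\log b+\EE(\psi_I)\}-CN\delta^{1/2}(\log b)^{7/8}-\zeta_j,
$$
where $\E\zeta_j\le CN\delta^{1/2}$.

By \eqref{eq:bellman} and Taylor's formula, each summand is $1+o(1)$ times the contribution of its block to $\Phi_j-\Phi_{j+1}$, uniformly. On an inactive block $f(p_I)\le f(\varepsilon)$, so all inactive blocks together contribute at most $A(\beta)NT^{3/4}f(\varepsilon)$ to $\Phi_0-\Phi_J$. Also $\Phi_J\le A(\beta)Nt_J^{3/4}f(1/2)$ and $t_J\sim\varepsilon T$. Summing over $j<J$ and taking expectations, we find
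$$
\liminf_Nm_N\ge A(\beta)\big\{f(p)-f(\varepsilon)-\varepsilon^{3/4}f(1/2)\big\}-C(\log b)^{-1/8}.
$$
Letting $b\to\infty$ and then $\varepsilon\to0$ proves (ii).

\subsection*{Completion of the Shape Theorem}

Compare Proposition \ref{pr:main} at $p=1/2$ with \eqref{eq:order}. Part (i) shows that $\liminf M_b/\log b>0$, and part (ii) shows that $\limsup M_b/\log b<\infty$. Since $A$ is strictly increasing, the two parts together force these limits to agree. So $\alpha$ exists, and
\begin{equation}\label{eq:plane}
m_N\to A(\alpha)f(p)\quad\text{for every }p\in(0,1).
\end{equation}
The field $\varphi$ has stationary increments, so its mean passage times depend only on the difference of the endpoints.

We now pass to the free field $\varphi_n$ on the box. From here on, $L$ refers to $\varphi_n$ and $L^\infty$ refers to $\varphi$. By the Markov property, $\varphi=\varphi_n+Y$ on the box, where $Y$ is the harmonic extension of the boundary values of $\varphi$ and is independent of $\varphi_n$. Jensen's inequality gives $\E L(u,v)\le\E L^\infty(u,v)$.

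If $S_\tau$ is the point where simple random walk first hits the boundary, the covariance of $\varphi_n$ is
\begin{equation}\label{eq:green}
G(u,v)=\E_u[\pk(S_\tau-v)]-\pk(u-v)
\end{equation}
(Lawler and Limic 2010, Section 4.6). For $u$ and $v$ at distance at least $\varepsilon n$ from the boundary, the first term is $(2/\pi)\log n+O_\varepsilon(1)$. It follows that
$$
\Var[Y(u)-Y(v)]=2\pk(u-v)-\Var[\varphi_n(u)-\varphi_n(v)]=O_\varepsilon(1).
$$
The expected oscillation of $Y$ over these points is then $O_\varepsilon((\log n)^{1/2})$. For such $u\le v$ we therefore have $\E L(u,v)\ge\E L^\infty(u,v)-O_\varepsilon(n(\log n)^{1/2})$.

Extending a path by fixed pieces adds weight of mean zero, so $\E L(u,v)$ is nonnegative and increases with the rectangle spanned by $u$ and $v$. We can thus approximate a rectangle that touches the boundary from inside, and a degenerate rectangle from outside. By \eqref{eq:plane} and the continuity of $\Gamma$,
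$$
\frac{\E L(u_n,v_n)}{n(\log n)^{3/4}}\to\Gamma(v-u)
\quad\text{whenever }u_n\le v_n,\ u_n/n\to u,\ v_n/n\to v .
$$
By compactness, this convergence is uniform over all pairs of endpoints.

Lastly, \eqref{eq:kernel} and \eqref{eq:green} give $G(u,v)\le C\log\{4n/(1+|u-v|)\}$, so the weight of any directed path has variance at most $Cn^2$. There are $O(n^4)$ pairs of endpoints, and \eqref{eq:gauss} yields
$$
\E\Big[\max_{u\le v}|L(u,v)-\E L(u,v)|\Big]\le Cn(\log n)^{1/2}.
$$
This completes the proof of Theorem \ref{th:gff}.

For Corollary \ref{co:straight}, note that any vertex $z$ of a heaviest path satisfies $L(0,z)+L(z,(n,n))=L(0,(n,n))$. If $z$ is at distance at least $\varepsilon n$ from the diagonal, then the strict concavity of $f$ gives $\Gamma(z)+\Gamma((n,n)-z)\le\Gamma(n,n)-c_\varepsilon n$. By Theorem \ref{th:gff}, the probability that some $z$ has both properties tends to zero.

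\medskip
\noindent{\sl Remark.} The policy in the lower bound never moves a vertex once it has been placed. To first order, then, a chooser who must commit to the path one scale at a time does as well as one who optimizes over all scales together.

\section{Two Conjectures}\label{se:conj}

For the branching random walk we have proved only the order of growth. We conjecture that $\E[L_n]/\{n(\log n)^{3/4}\}$ converges. The argument of Section \ref{se:shape} does not apply as it stands, because the dyadic grid leaves a log-periodic factor in the analog of Lemma \ref{lm:local}. The block problems for different slopes then need not be rescalings of one another.

Our second conjecture concerns the rate in Corollary \ref{co:straight}. At the coarsest scale, the Bellman policy changes the slope by an amount of order $(\log n)^{-1/2}$. This suggests that, in both models, the greatest distance from the diagonal to the heaviest path has order $n(\log n)^{-1/2}$. A proof would need much finer control of the mean than Theorem \ref{th:gff} provides.

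\end{document}
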